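# A polynomial local–global principle for similar sublattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a positive definite integral lattice of rank $n\ge 9$ with $NL^*\subset L$. We prove that, for every $c\ge (nN)^C$, the existence of a similar sublattice of norm $c$ is decided by local conditions and spinor norms, and we give an asymptotic formula for the number of such sublattices. Here $C$ is an absolute constant. There is no hypothesis on the class number of $L$ or on the prime factors of $c$, and the threshold is optimal up to the value of $C$. The method also shows that Kneser's $p$-neighbour graph on even unimodular lattices of rank $n$ has diameter of exact order $1+n\log n/\log p$.

## 1. Introduction

All lattices are positive definite. We write $M(c)$ for the lattice $M$ with its inner product multiplied by $c$. A *similar sublattice of norm $c$* of $L$ is a sublattice isometric to $L(c)$. The basic questions are which $c$ occur, and how often.

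### 1.1. Previous results

In rank at most 4, exact counts have been obtained from quadratic and quaternion arithmetic [BM, BHM, BSZ]. Baake, Heuer and Moody [BHM], who solved the case $A_4$, note that results in higher dimensions are sparse.

The best general existence criterion I know is due to Conway, Rains and Sloane [CRS]. In even rank $n$, it is necessary that $c$ be a norm from $\mathbb Q\big(\sqrt{(-1)^{n/2}\det L}\big)$. This is sufficient if $L$ is maximal and has class number one. By Watson's theorem, class number one forces $n\le10$. They treat some further lattices by explicit multiplications, and remark that they know no general method other than direct search.

The local–global theorems for representations of one lattice by another [HKK, EV, ELMW] require the ranks to differ by at least 3. Local Hecke series count sublattices without determining their isometry class; see [BT].

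For a *fixed* genus, equidistribution of Hecke operators gives asymptotics as the parameter tends to infinity [COU, GMO]. Chenevier [Ch] carries this out for Kneser neighbours. A qualitative form of Theorem 1, for a fixed lattice, is within reach of these methods. However, they use a single spectral gap, which must overcome the mass of the genus. For unimodular lattices the mass is $n^{n^2/4+o(n^2)}$, while the gap saves a factor $c^{O(n)}$. This requires $c\ge n^{\Omega(n)}$. The main new point here is a threshold that is **polynomial in the rank and the level, uniformly over all lattices**.

### 1.2. Results

The mass of a set of isometry classes is $\sum 1/|O(M_i)|$.

**Theorem 1.** *There is an absolute, effective constant $C$ with the following property. Let $L,M$ be integral lattices of rank $n\ge9$ with $NL^*\subset L$ and $NM^*\subset M$. Let $c\ge(nN)^C$ be an integer, and let $S(c)$ be the number of sublattices of $L$ in the spinor genus of $M(c)$. Then*
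$$\#\{M'\subset L: M'\cong M(c)\}=(1+\varepsilon)\,\frac{S(c)}{|O(M)|\,\operatorname{mass}(\operatorname{spn}M)},\qquad |\varepsilon|\le c^{-n/10^6}.$$
*In particular, $L$ contains a copy of $M(c)$ if and only if $S(c)>0$.*

The case $M=L$ counts similar sublattices. The number $S(c)$ depends only on local lattices and spinor norms. It simplifies under the following condition:

$(*)$ every $M_p$ has a Jordan component of rank at least 3.

This holds, for example, whenever $N<2^{n/2-1}$. Under $(*)$ the genus is a single proper spinor genus [OM, §§92, 93, 102], so
$$S(c)=\prod_p\#\{\Lambda\subset L_p:\Lambda\cong M_p(c)\}.\tag{1}$$

The first corollary removes the class number hypothesis from [CRS], for all but polynomially many $c$.

**Corollary 2.** *Let $L$ be integral of even rank $n\ge10$ with $NL^*\subset L$, and maximal subject to $(x,x)\in a\mathbb Z$ for some $a$. An integer $c\ge(nN)^C$ is the norm of a similar sublattice of $L$ if and only if it is a norm from $\mathbb Q\big(\sqrt{(-1)^{n/2}\det L}\big)$.*

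For example, this applies to $A_n$ when $n\ge10$ is even and $n+1$ is squarefree.

**Corollary 3.** *Let $n\ge12$ be divisible by 4, let $L$ be unimodular of rank $n$, and let $c\ge n^C$.*

*(a) $L$ contains a copy of $M(c)$ for every unimodular $M$ of the same rank and parity. In particular, $L$ has a similar sublattice of norm $c$. If $L$ is even and $c$ is squarefree, the number of these is*
$$\frac{1+\varepsilon}{|O(L)|\operatorname{mass}(\operatorname{gen}L)}\ \prod_{p\mid c}\ \prod_{i=0}^{n/2-1}(1+p^i),\qquad |\varepsilon|\le c^{-n/10^6}.$$

*(b) $L$ contains $n$ orthogonal vectors of norm $c$, unless $L$ is even and $c$ is odd.*

Part (b) says that $L$ arises by Construction A from a self-dual code over $\mathbb Z/c$. This question has been studied for individual lattices; see [HaM].

Part (a) also bears on the function $\phi(c)$ of Conway and Sloane [CS], the least rank of an integral lattice $M$ such that $M(c)$ embeds in no $\mathbb Z^d$. It gives $\phi(c)\ge c^{1/C}-11$. The best previous lower bound I know is of order $(\log c)^2$ [BCIL].

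Polynomial dependence on both $n$ and $N$ is necessary.

**Proposition 4.** *Let $n$ be a large multiple of 4 and $N$ a power of 4. There are an integral lattice $L$ of rank $n$, satisfying $(*)$ and $NL^*\subset L$, and an integer $c\ge nN/80$, such that every $L_p$ has a similar sublattice of norm $c$ but $L$ has none.*

Theorem 1 follows from a statement about arbitrary Hecke correspondences. Let $V$ be a positive definite rational quadratic space of dimension $n\ge9$, and let $N$ be even. Call a lattice $L\subset V$ *$N$-bounded* if, after dividing the form by some rational $a_L>0$, it is even and satisfies $NL^*\subset L$. Put
$$K_L=SO(V_{\mathbb R})\times\prod_pSO(L_p),\qquad h(L,M)=\min_{\lambda\in\mathbb Q^\times}[L+\lambda M:L\cap\lambda M].$$
Let $\mathfrak m_0(M)=\sum1/|SO(M_i)|$, summed over the proper classes in the proper spinor genus $\operatorname{spn}^+M$.

**Theorem 5.** *There is an absolute, effective constant $C_1$ with the following property. Let $L,M\subset V$ be $N$-bounded, and let $\mathcal O$ be a $K_L$-orbit of lattices in the genus of $M$. Let $h>1$ be the value of $h(L,\cdot)$ on $\mathcal O$, let $P$ be its largest prime factor, and put $D=(nN)^{9n}$. If $h\ge\big(D\min(P,D^n)\big)^{C_1}$, then*
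$$\#\{\gamma\in SO(V):\gamma M\in\mathcal O\}=(1+\varepsilon)\frac{|\mathcal O\cap\operatorname{spn}^+M|}{\mathfrak m_0(M)},\qquad|\varepsilon|\le h^{-1/200}.$$

For unimodular $L$ one has $h(L,\gamma L)=[L:L\cap\gamma L]^2$. So Theorem 5 also counts coincidence rotations of a given large index.

**Corollary 6.** *For every prime $p$ and every multiple $n\ge16$ of 8, the $p$-neighbour graph on the classes of even unimodular lattices of rank $n$ has diameter $\asymp 1+n\log n/\log p$, with absolute implied constants.*

I do not treat ranks 5 to 8. I have not optimised $C$, and the value given by the proof is very large.

### 1.3. Method

We decompose automorphic functions on $SO(V)$ by their rank $r$ at a prime, in the sense of Howe [Ho], and prove two estimates.

* The rank $r$ part of a point mass has norm at most $(pD)^{O(r)}$ (Proposition 9).
* A correspondence of height $h$ contracts the rank $r$ part by a power of $h^{-r}$ (Proposition 10).

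Both exponents are linear in $r$, so the error is a geometric series. Balancing density against decay follows Sarnak and Xue [SX]. Deriving decay from an abelian unipotent subgroup goes back to Kazhdan and Howe. The main new ingredient is the pointwise density bound, uniform in $n$, which comes from counting rational rotations in Cayley coordinates. No Ramanujan bound or endoscopic classification is used.

## 2. Preliminaries

In §§2–7, $N$ is even, $T=nN$ and $D=T^{9n}$. We write $N_p,c_p,h_p$ for the $p$-parts of $N,c,h$. The number $h_p(L,M)$ depends only on $L_p$ and $M_p$, and $\log h_p$ satisfies the triangle inequality.

Let $G=SO(V)$. Let $G^+(\mathbb Q_p)$ and $G^+(\mathbb A)$ be the images of the spin groups. They are normal subgroups with abelian quotient. We have $\operatorname{gen}L=G(\mathbb A)L$ and $\operatorname{spn}^+L=G(\mathbb Q)G^+(\mathbb A)L$.

We let $x\otimes y$ act by $z\mapsto(y,z)x$, and put $x\wedge y=x\otimes y-y\otimes x$. This identifies $\wedge^2V$ with the skew-adjoint operators.

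### 2.1. Standard facts

**(F1)** $\mathbb Z^r$ has at most $e^r$ sublattices of index $e$, hence at most $Y^{r+1}$ of index at most $Y$. The module $\mathbb Z_p^r$ has at most $4p^{a(r-1)}$ sublattices of index $p^a$. By duality, the same bounds hold for overlattices.

**(F2)** The successive minima of a Euclidean lattice $\Lambda$ of rank $r$ satisfy $\lambda_i(\Lambda)\lambda_{r+1-i}(\Lambda^*)\le r$ [Ba]. Also, $\Lambda$ has a basis of vectors of length at most $r\lambda_r(\Lambda)$.

**(F3)** The Tamagawa number of $G$ is 2 [We].

**(F4)** Since $n\ge9$, each $V_p$ is isotropic. In a unitary representation of $\operatorname{Spin}(V_p)$, a vector fixed by an unbounded subgroup is fixed by the whole group [HoM]. The product $\operatorname{Spin}(V)\operatorname{Spin}(V_p)$ is dense in the adelic spin group [PR, Theorem 7.12].

**(F5)** Call a lattice in $V_p$ *$a$-maximal* if it is maximal subject to $(x,x)\in2a\mathbb Z_p$. Let $\Lambda$ be $a$-maximal and $\Lambda'$ be $p^ta$-maximal. Then there is a Witt decomposition
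$$V_p=\langle e_1,f_1\rangle\perp\dots\perp\langle e_k,f_k\rangle\perp V_0,$$
with $e_i,f_i$ isotropic, $(e_i,f_i)=a$, and $V_0$ anisotropic of dimension at most 4, such that
$$\Lambda=\bigoplus_i(\mathbb Z_pe_i+\mathbb Z_pf_i)\oplus\Lambda_0,\qquad \Lambda'=\bigoplus_i(\mathbb Z_pp^{\alpha_i}e_i+\mathbb Z_pp^{t-\alpha_i}f_i)\oplus\Lambda_0'.$$
Here $\alpha_i\in\mathbb Z$ and $p^{\lceil t/2\rceil}\Lambda_0\subset\Lambda_0'\subset p^{\lfloor t/2\rfloor}\Lambda_0$. This is Eichler's elementary divisor theorem [Ei, §9], [OM, §§82, 91].

A *hull* at $p$ of an $N$-bounded lattice $L$ is an $a_L$-maximal lattice $\hat L\supset L_p$. Taking duals for the rescaled form, we have
$$N\hat L\subset L_p\subset\hat L\subset L_p^*.$$
A Witt decomposition is *adapted* to $L$ if some hull is the direct sum of its intersections with $V_0$ and with the lines $\mathbb Q_pe_i$, $\mathbb Q_pf_i$.

### 2.2. Automorphic functions and rank

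Give $X=G(\mathbb Q)\backslash G(\mathbb A)$ its invariant probability measure. Let $\pi$ be the right regular representation on $L^2(X)$. Let $\Pi$ be the orthogonal projection onto the $G^+(\mathbb A)$-invariant functions. It commutes with $\pi$.

Let $\mathfrak m(L)=\sum 1/|SO(L_i)|$, summed over the proper classes in $\operatorname{gen}L$. For $L'\in\operatorname{gen}L$ put
$$\delta_{L,L'}(g)=\mathfrak m(L)\cdot\#\{\gamma\in G(\mathbb Q):\gamma L'=gL\}.\tag{2}$$
This is the uniform probability density on a single $K_L$-orbit in $X$, and $\|\delta_{L,L'}\|^2=\mathfrak m(L)|SO(L')|$.

Set
$$m=2\lfloor(n-3)/6\rfloor,\qquad s=\lceil m/16\rceil.$$
The Witt index $k$ of any $V_p$ is at least $\lfloor(n-3)/2\rfloor\ge3$. Hence
$$m\ge2,\qquad m+s\le k,\qquad n\le7m\le112s,\qquad s-1<m/16.\tag{3}$$

Given a Witt decomposition of $V_p$, put
$$E=\langle e_1,\dots,e_m\rangle,\qquad F=\langle f_{m+1},\dots,f_{m+s}\rangle,\qquad U=1+E\wedge F.$$
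Since $E\oplus F$ is totally isotropic, $U\cong E\otimes F$ is an abelian subgroup of $G^+(\mathbb Q_p)$. Fix a character $\psi$ of $\mathbb Q_p$ with kernel $\mathbb Z_p$. The characters of $U$ are given by $1+x\wedge y\mapsto\psi(\xi(x,y))$, where $\xi$ is a bilinear form on $E\times F$.

For $0\le r\le s$, let $\Pi_r$ be the spectral projection of $\pi|_U$ onto the forms $\xi$ of rank $r$. These projections are mutually orthogonal and sum to the identity. They do not change if the form on $V$ is rescaled.

For every $p$ and every Witt decomposition,
$$\Pi_0=\Pi.\tag{4}$$
Indeed, by (F4) the $U$-invariant functions are the $G^+(\mathbb Q_p)$-invariant ones. They form a $G(\mathbb A)$-stable space, so continuous functions are dense in it. By normality and strong approximation, such a continuous function is $G^+(\mathbb A)$-invariant.

## 3. Counting rational rotations

In this section $L$ is even and $NL^*\subset L$. Use the Cayley coordinate $\beta\in\wedge^2V$, with
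$$\gamma(\beta)=(1-N\beta)(1+N\beta)^{-1}.$$
Differentiating gives
$$\gamma^{-1}d\gamma=-2N(1-N\beta)^{-1}\,d\beta\,(1+N\beta)^{-1}.\tag{5}$$
Hence $\omega=\det(1+N\beta)^{1-n}d\beta$ is an invariant rational volume form on $G$. We normalise the volume element $d\beta$ so that $\wedge^2L$ has covolume 1. The Tamagawa measure is $\tau=\prod_v|\omega|_v$.

Give $G(\mathbb R)$ the bi-invariant Riemannian metric induced by the Hilbert–Schmidt norm $|\cdot|$. Let $\mathcal B$ be the ball of radius $1/4$ about $1$, and define the probability density
$$f(\gamma)=\tau_\infty\{g\in\mathcal B:\gamma g\in\mathcal B\}/\tau_\infty(\mathcal B)^2.$$
For rational $\beta$ put $\nu(\beta)=[L+\beta L^*:L]$.

**Lemma 7.** *If $Q\ge D$, then $\displaystyle\sum_{\nu(\beta)\le Q^2}f(\gamma(\beta))\le2^{n+1}Q^{2n}$.*

*Proof.* **Step 1: sums over fine lattices.** We claim that any lattice $\mathfrak a\subset\wedge^2V_{\mathbb R}$ of covering radius at most $1/(8Nn^2)$ satisfies
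$$\sum_{\beta\in\mathfrak a}f(\gamma(\beta))\le2^n/\operatorname{covol}(\mathfrak a).\tag{6}$$

Let $\mathcal B'$ be the ball of radius $(1+n^{-2})/4$, and put
$$f'(\gamma)=\tau_\infty\{g\in\mathcal B:\gamma g\in\mathcal B'\}/\tau_\infty(\mathcal B)^2.$$
The metric has nonnegative curvature, so Bishop–Gromov comparison gives $\int f'\,d\tau_\infty\le(1+n^{-2})^{n^2/2}<2$.

On the support of $f'$ we have $|\gamma-1|\le0.51$. Thus $|N\beta|<1$ there, and $\det(1+N\beta)\le e^{1/2}<2$. It follows that $\int f'(\gamma(\beta))\,d\beta\le2^n$.

By (5), the map $\beta\mapsto\gamma(\beta)$ is $2N$-Lipschitz. Therefore $f(\gamma(\beta))\le f'(\gamma(\beta'))$ for every $\beta'$ in the Voronoi cell of $\beta\in\mathfrak a$. Integrating over the cells proves (6).

**Step 2: covering by lattices.** By the normal form for alternating forms, $\beta=\sum_i(a_i/d_i)\,x_i\wedge y_i$, where the fractions are reduced and the $x_i,y_i$ are part of a basis of $L$. Then $\nu(\beta)=\prod d_i^2$, and $\beta\in\wedge^2L'$ for $L'=L+\sum\mathbb Zx_i/d_i$. So it suffices to sum over $\beta\in\wedge^2L'$, for all $L'\supset L$ of index at most $Q$.

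Given $L'$, let $W$ be the intersection of $L'^*$ with the span of its vectors of length at most $T^3$. Let $j=\operatorname{rank}W$. Every nonzero vector of $L^*\supset L'^*$ has length at least $N^{-1/2}$. By (F2), $L'$ has $n$ independent vectors, of which $n-j$ have length at most $n/T^3\le T^{-2}$ and the other $j$ have length at most $n\sqrt N\le T$.

Divide these last $j$ vectors by $T^3$ and adjoin them to $L'$. The resulting lattice $L''$ has $[L'':L]\le QT^{3j}$, and has $n$ independent vectors of length at most $T^{-2}$. So $\wedge^2L''$ has covering radius at most $n^2T^{-4}/2\le1/(8Nn^2)$. Its covolume is $[L'':L]^{1-n}$. By (6),
$$\sum_{\beta\in\wedge^2L'}f(\gamma(\beta))\le2^n(QT^{3j})^{n-1}.$$

**Step 3: large $j$ is rare.** By a packing argument, $L^*$ has at most $(1+2nT^3\sqrt N)^n\le T^{5n}$ vectors of length at most $nT^3$. By (F2), there are therefore at most $T^{5nj}$ possibilities for $W$.

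Fix $W$, and put $W_0=L^*\cap\mathbb QW$ and $a=[W_0:W]$. Then $L'^*$ is determined by its image in $L^*/W_0\cong\mathbb Z^{n-j}$, which has index at most $Q/a$, together with a homomorphism from that image to $W_0/W$. By (F1) there are at most $(Q/a)^{n-j+1}a^{n-j}\le Q^{n-j+1}$ possibilities.

The sum in the lemma is thus at most
$$\sum_{j=0}^nT^{5nj}\,Q^{n-j+1}\,2^n(QT^{3j})^{n-1}\le2^nQ^{2n}\sum_{j\ge0}(T^{8n}/Q)^j\le2^{n+1}Q^{2n}.\qquad\square$$

Next define a compact open subgroup $J=\prod_\ell J_\ell$ by
$$J_\ell=SO(L_\ell)\quad(\ell\nmid N),\qquad J_\ell=G(\mathbb Q_\ell)\cap(1+2N\,L_\ell\otimes L_\ell)\quad(\ell\mid N).$$
Here $L_\ell\otimes L_\ell=\{A:AL_\ell^*\subset L_\ell\}$ is closed under products and adjoints. Hence $J_\ell$ is a group, and it preserves every lattice between $L_\ell$ and $L_\ell^*$.

For $\ell\mid N$, the Cayley map is a bijection $\wedge^2L_\ell\to J_\ell$, with inverse $1+2NA\mapsto-A(1+NA)^{-1}$. Since $\det(1+N\beta)$ is a unit on $\wedge^2L_\ell$, we get $\tau_\ell(J_\ell)=1$. For $\ell\nmid N$,
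$$\tau_\ell(J_\ell)=\ell^{-\dim G}|SO(L/\ell L)|=(1\pm\ell^{-n/2})\prod_{1\le i<n/2}(1-\ell^{-2i}),$$
where the first factor is absent for odd $n$. Therefore $\tau(J)\ge\zeta(5)^{-1}\prod_{i\ge1}\zeta(2i)^{-1}>1/2$.

Let $\varphi$ be the indicator function of $\mathcal B\times J$ divided by its Tamagawa measure, and put
$$\delta(g)=2\sum_{\gamma\in G(\mathbb Q)}\varphi(\gamma g).$$
By (F3), $\delta$ is a probability density on $X$. It is right $J$-invariant.

Fix a prime $p$ and a Witt decomposition adapted to $L$, with hull $\hat L$. Put $\Lambda_E=\hat L\cap E$ and $\Lambda_F=\hat L\cap F$. Since $N\hat L\subset L_p$ and $N$ is even,
$$G(\mathbb Q_p)\cap(1+N^4\,\hat L\otimes\hat L)\subset J_p.\tag{7}$$

**Lemma 8.** *(a) $\|\delta\|^2\le D^{3n}$.*

*(b) Let $x\in\Lambda_E$ and $y\in\Lambda_F$ be primitive, let $q\ge D$ be a power of $p$, and put $u=1+q^{-1}x\wedge y$. Then $\langle\pi(u)\delta,\delta\rangle\le q^{10}$.*

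*Proof.* For any $u\in G(\mathbb Q_p)$, unfolding gives
$$\langle\pi(u)\delta,\delta\rangle=2\sum_{\gamma}\int\varphi(\gamma gu)\varphi(g)\,d\tau(g)\le\frac4{|JuJ/J|}\sum_{\gamma\in G(\mathbb Q)\cap Ju^{-1}J}f(\gamma).\tag{8}$$
Every $\gamma$ that contributes has the form $\gamma(\beta)$ with $\beta$ rational.

*The denominator of $\beta$.* In $\mathbb Z$-bases of $L^*$ and $L^*\oplus L$, consider the $2n\times n$ matrix of the map
$$\Phi(\gamma)=\Big(\frac{1+\gamma}2,\frac{1-\gamma}{2N}\Big)=(1,\beta)\circ\frac{1+\gamma}2.$$
Let $\|\Phi\|_\ell$ be the largest $\ell$-adic absolute value of an $n\times n$ minor. By the Smith normal form, the corresponding quantity for $(1,\beta)$ is the $\ell$-part of $\nu(\beta)$. Since $|\det\frac{1+\gamma}2|_\infty\le1$, the product formula gives
$$\nu(\beta)\le\prod_\ell\|\Phi(\gamma)\|_\ell.$$
If $\gamma\in J_\ell$, then $\Phi(\gamma)$ is $\ell$-integral. So for $u=1$ we have $\nu(\beta)=1$. Lemma 7 with $Q=D$ and (8) then give $\|\delta\|^2\le2^{n+3}D^{2n}$, which proves (a).

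In case (b), write $\gamma=j_1u^{-1}j_2=j_1j_2-q^{-1}j_1(x\wedge y)j_2$ with $j_1,j_2\in J_p$. Then $\Phi(\gamma)$ is a $p$-integral matrix plus a matrix of rank 2 with entries in $(2qN^3)^{-1}\mathbb Z_p$. Expanding the minors gives $\|\Phi(\gamma)\|_p\le(qN^4)^2$. So Lemma 7 applies with $Q=qN^4$.

*The size of the double coset.* Choose $x'\in\hat L\cap\langle f_1,\dots,f_m\rangle$ and $y'\in\hat L\cap\langle e_{m+1},\dots,e_{m+s}\rangle$ with $(x,x')=(y,y')=1$. Then
$$\hat L=(\mathbb Z_px+\mathbb Z_px')\perp(\mathbb Z_py+\mathbb Z_py')\perp L_1,$$
with $L_1$ of rank $n-4$. For $z\in L_1$,
$$\exp(z\wedge x')=1+z\wedge x'-\tfrac12(z,z)\,x'\otimes x'.$$
So by (7), $j=\exp(w\wedge y')\exp(z\wedge x')$ lies in $J_p$ for all $z,w\in N^4L_1$. Modulo $\mathbb Z_px'+\mathbb Z_py'$ we have $jx\equiv x+z$ and $jy\equiv y+w$.

The coset $juJ$ determines the lattice
$$ju\hat L+\hat L=\hat L+q^{-1}(\mathbb Z_p\,jx+\mathbb Z_p\,jy).$$
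This lattice determines $z$ and $w$ modulo $qL_1$. Therefore $|JuJ/J|\ge(q/N^4)^{2n-8}$.

Now (8) gives $\langle\pi(u)\delta,\delta\rangle\le2^{n+3}N^{16n}q^8\le D^2q^8\le q^{10}$. $\square$

The essential feature of (b) is that its exponent does not depend on $n$.

## 4. The density bound

**Proposition 9.** *Let $L$ be $N$-bounded and $L'\in\operatorname{gen}L$. Then $\|\delta_{L,L'}\|^2\le D^{3n}$. For every prime $p$, every Witt decomposition of $V_p$ adapted to $L$, and $1\le r\le s$,*
$$\|\Pi_r\delta_{L,L'}\|^2\le(pD^{336})^{35r}.$$

*Proof.* Rescale the form so that $a_L=1$. We first prove the bounds for the function $\delta$ of §3. The first bound is Lemma 8(a).

Let $b$ be the least power of $p$ with $b\ge D^{336}$. By (3), $b^s\ge D^{3n}$. Let $I$ be the average of
$$\langle\pi(1+b^{-3}x\wedge y)\delta,\delta\rangle$$
over independent Haar-random $x\in\Lambda_E$ and $y\in\Lambda_F$.

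The event that $x\in b\Lambda_E$ or $y\in b\Lambda_F$ has probability at most $2b^{-s}$. By Lemma 8(a) it contributes at most 2 to $I$. Outside this event, $b^{-3}x\wedge y=q^{-1}x_0\wedge y_0$ with $x_0,y_0$ primitive and $b\le q\le b^3$. So Lemma 8(b) gives
$$I\le b^{30}+2.$$

Let $\sigma$ be the spectral measure of $\delta$ for $U$. Averaging first over $y$ gives
$$I=\int\operatorname{Prob}_x\big[\xi(x,\Lambda_F)\subset b^3\mathbb Z_p\big]\,d\sigma(\xi).$$
By (7), $\delta$ is fixed by $1+N^4\Lambda_E\wedge\Lambda_F$. Hence $\sigma$ is supported on the forms with $\xi(\Lambda_E,\Lambda_F)\subset N^{-4}\mathbb Z_p$. For such a form of rank $r$, the Smith normal form shows that the integrand is at least $(b^3N^4)^{-r}$. The integrand is nonnegative everywhere, so
$$\|\Pi_r\delta\|^2\le(b^3N^4)^r(b^{30}+2)\le b^{35r}\le(pD^{336})^{35r}.$$

Now let $\delta'$ be the function of §3 attached to $L'$. Then $\delta_{L,L'}$ is the average of $\pi(g^{-1})\delta'$ over the compact coset $\{g\in G(\mathbb A):gL=L'\}$. Each such $g$ carries a Witt decomposition adapted to $L$ to one adapted to $L'$. So each $\pi(g^{-1})\delta'$ satisfies both bounds, and so does their average. $\square$

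## 5. Decay on the rank $r$ part

**Proposition 10.** *Let $L,M\subset V$ be $N$-bounded, let $p$ be prime, and put*
$$\theta_p=\min\big(1,\ 10^4N_p^{\,n}\,h_p(L,M)^{-1/72}\big).$$
*There are a Witt decomposition adapted to both lattices, and compact subgroups $\Gamma_1\subset SO(L_p)$ and $\Gamma_2\subset SO(M_p)$, with the following property. The projections $A_p,B_p$ onto their fixed vectors commute with every $\Pi_r$, and*
$$\|B_p\Pi_rA_p\|\le\theta_p^{\,r}\qquad(1\le r\le s).$$

*Proof.* **Step 1: the decomposition.** Apply (F5) to hulls $\hat L,\hat M$, and write $\alpha_i=t/2+x_i$. By permuting the planes and interchanging $e_i$ with $f_i$, we may assume that $|x_1|\ge|x_2|\ge\cdots$ and that the signs of the $x_i$ alternate.

Compare $\hat M$ with $p^{\lfloor t/2\rfloor}\hat L$. The $i$-th plane contributes $2|x_i|$ to the exponent of the index defining $h_p$. The space $V_0$ contributes $0$ if $t$ is even, and at most 4 if $t$ is odd. In the latter case $\sum|x_i|\ge k/2\ge3/2$. Hence
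$$\log_ph_p(\hat L,\hat M)\le5\sum_{i\le k}|x_i|.$$

Let $\alpha$ be an integer median of $\alpha_1,\dots,\alpha_m$. Put $\mu_i=\alpha_i-\alpha$ and $|\mu|=\sum_{i\le m}|\mu_i|$. Pairing consecutive indices, and using $k\le n/2\le7m/2$, we get
$$|\mu|\ge\sum_{i\le m}|x_i|\ge\tfrac27\sum_{i\le k}|x_i|.$$
The lattices $L_p,M_p$ have index at most $N_p^n$ in their hulls. Therefore
$$p^{18|\mu|}\ge h_p(\hat L,\hat M)\ge h_p(L,M)\,N_p^{-2n}.\tag{9}$$

Embed $GL(E)$ in $G(\mathbb Q_p)$ by letting it act contragrediently on $\langle f_1,\dots,f_m\rangle$ and trivially on the remaining summands. It normalises $U$ and preserves ranks, so it commutes with $\Pi_r$. Let $\Gamma_1,\Gamma_2$ be the principal congruence subgroups of level $N_p$ in $GL(\hat L\cap E)$ and $GL(\hat M\cap E)$. For $g\in\Gamma_1$ we have $(g-1)\hat L\subset N_p\hat L\subset L_p$. So $\Gamma_1\subset SO(L_p)$, and likewise $\Gamma_2\subset SO(M_p)$.

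**Step 2: the spectral measures.** Let $v,w$ lie in the range of $\Pi_r$ and be fixed by $\Gamma_1,\Gamma_2$ respectively. To a form $\xi$ of rank $r$, associate the first $r$ linearly independent columns of the $m\times s$ matrix $(\xi(e_i,f_j))$. This is a Borel, $GL(E)$-equivariant map to the set of $m\times r$ matrices of rank $r$.

Push the spectral measures of $v,w$ forward to measures $\sigma_v,\sigma_w$ on this set. They are invariant under $\Gamma_1,\Gamma_2$ respectively. For any countable Borel partition $\{Z\}$, Cauchy–Schwarz gives
$$|\langle v,w\rangle|\le\sum_Z\sqrt{\sigma_v(Z)\sigma_w(Z)}.\tag{10}$$

Write $z_1,\dots,z_m\in\mathbb Q_p^r$ for the rows of a matrix $z$. For lattices $R,R'\subset\mathbb Q_p^r$ put
$$Z_1(R)=\Big\{z:\sum_i\mathbb Z_pz_i=R\Big\}\ \subset\ H_1(R)=R^m,$$
$$Z_2(R')=\Big\{z:\sum_i\mathbb Z_pp^{\mu_i}z_i=R'\Big\}\ \subset\ H_2(R')=\prod_ip^{-\mu_i}R'.$$

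If $N_p>1$, the $\Gamma_1$-orbits in $Z_1(R)$ are cosets of $N_pH_1(R)$. If $N_p=1$, then $Z_1(R)$ is a single orbit, and it fills a proportion at least $\prod_{i\ge1}(1-2^{-i})>1/4$ of $H_1(R)$. On each orbit, $\sigma_v$ is a multiple of additive Haar measure. Therefore
$$\sigma_v\big(Z_1(R)\cap Z_2(R')\big)\le4N_p^{mr}\,\sigma_v(Z_1(R))\,\frac{\operatorname{vol}(H_1(R)\cap H_2(R'))}{\operatorname{vol}H_1(R)}.$$
The symmetric inequality holds for $\sigma_w$.

Put $a_R=\sigma_v(Z_1(R))^{1/2}$, $b_{R'}=\sigma_w(Z_2(R'))^{1/2}$ and $\Delta(R,R')=\log_p[R+R':R\cap R']$. Then (10) gives
$$|\langle v,w\rangle|\le4N_p^{mr}\sum_{R,R'}a_Rb_{R'}\,p^{-\frac12\sum_i\Delta(R,\,p^{-\mu_i}R')}.\tag{11}$$

**Step 3: Schur's test.** Let $p^{d_1},\dots,p^{d_r}$ be the elementary divisors of $R'$ relative to $R$. Then $\Delta(R,p^{-\mu_i}R')=\sum_j|d_j-\mu_i|$. Since $0$ is a median of the $\mu_i$, every integer $d$ satisfies
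$$\sum_i|d-\mu_i|\ge\max(|\mu|,\ m|d|/2).$$
So the power of $p$ in (11) is at most $p^{-r|\mu|/4}\,p^{-m\Delta(R,R')/8}$.

For fixed $R$, (F1) shows that at most $16(\Delta+1)p^{(r-1)\Delta}$ lattices $R'$ have $\Delta(R,R')=\Delta$. By (3), $m/8-(r-1)\ge m/16\ge1/8$. The symmetric kernel $p^{-m\Delta(R,R')/8}$ therefore has row sums at most
$$16\sum_{\Delta\ge0}(\Delta+1)2^{-\Delta/8}<2500.$$
Since $\sum a_R^2=\|v\|^2$ and $\sum b_{R'}^2=\|w\|^2$, Schur's test gives
$$|\langle v,w\rangle|\le10^4N_p^{mr}p^{-r|\mu|/4}\|v\|\|w\|.$$
Combine this with (9), the inequality $m+n/36\le n$, and the trivial bound $\|v\|\|w\|$. $\square$

## 6. Proof of Theorem 5

If $\mathcal O$ does not meet $\operatorname{spn}^+M$, both sides vanish. Otherwise write $\mathcal O=K_LM_1$ with $M_1\in\operatorname{spn}^+M$. By (2),
$$\#\{\gamma:\gamma M\in\mathcal O\}=\frac{|\mathcal O|}{\mathfrak m(M)}\,\langle\delta_{L,L},\delta_{M_1,M}\rangle.$$

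**The main term.** The set $\mathcal H=\{g:gM_1\in\operatorname{spn}^+M\}=G(\mathbb Q)G^+(\mathbb A)K_{M_1}$ is a normal subgroup of $G(\mathbb A)$. Its index is $\iota=\mathfrak m(M)/\mathfrak m_0(M)$. The function $\Pi\delta_{M_1,M}$ is constant on each coset of $\mathcal H$, and has the same integral there as $\delta_{M_1,M}$. So it equals $\iota\cdot1_{\mathcal H}$. Hence
$$\langle\delta_{L,L},\Pi\delta_{M_1,M}\rangle=\iota\,\frac{|\mathcal O\cap\operatorname{spn}^+M|}{|\mathcal O|}=\frac{\iota}{[K_L:K_L\cap\mathcal H]}\ge1.$$
This is the asserted main term. It remains to prove $|\langle v,w\rangle|\le h^{-1/200}$, where $v=(1-\Pi)\delta_{L,L}$ and $w=(1-\Pi)\delta_{M_1,M}$.

**The error term.** Apply Proposition 10 to $L$ and $M_1$, and put $\theta=\prod_p\theta_p$. If $p\nmid h$, then $\theta_p=1$. If $p\mid h$ and $p$ exceeds an absolute bound, then $10^4\le h_p^{1/144}$. Hence
$$\theta\le C_0N^nh^{-1/144}$$
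with $C_0$ absolute. Put $Y=\min\big((PD^{336})^{35},D^{3n}\big)$. If $C_1$ is large enough, the hypothesis on $h$ gives
$$2\theta Y\le h^{-1/200}.\tag{12}$$

Let $\Sigma=\{p:\theta_p<1\}$. This is a nonempty set of primes dividing $h$. For $p\in\Sigma$, let $\Pi^{(p)}_r$ be the projections for the decomposition in Proposition 10. By (4), $\Pi_0^{(p)}$ kills $v$ and $w$. By Proposition 9,
$$\|\Pi_r^{(p)}v\|\,\|\Pi_r^{(p)}w\|\le Y^r\qquad(r\ge1).$$

Operators at different primes commute. For $\mathbf r\in\{1,\dots,s\}^\Sigma$ put $\Pi_{\mathbf r}=\prod_p\Pi^{(p)}_{r_p}$. The vector $\Pi_{\mathbf r}v$ is fixed by every $A_p$, and $\Pi_{\mathbf r}w$ by every $B_p$. Inserting the operator $\prod_pB_p\Pi^{(p)}_{r_p}A_p$ into $\langle\Pi_{\mathbf r}v,\Pi_{\mathbf r}w\rangle$ therefore gives
$$|\langle v,w\rangle|\le\sum_{\mathbf r}\Big(\prod_p\theta_p^{\,r_p}\Big)\|\Pi_{\mathbf r}v\|\,\|\Pi_{\mathbf r}w\|.$$

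Put $\eta_p=\log\theta_p/\log\theta$. These weights are positive and sum to 1, so $\prod_p\theta_p^{\,r_p}\le\sum_p\eta_p\theta^{r_p}$ by the weighted AM–GM inequality. Applying Cauchy–Schwarz in the remaining coordinates of $\mathbf r$, and then (12), we obtain
$$|\langle v,w\rangle|\le\sum_p\eta_p\sum_{r\ge1}\theta^r\|\Pi_r^{(p)}v\|\,\|\Pi_r^{(p)}w\|\le\sum_{r\ge1}(\theta Y)^r\le h^{-1/200}.\qquad\square$$

## 7. Proof of Theorem 1

Double both forms and double $N$, so that the lattices and $N$ are even. It suffices to treat $c\ge T^{C}$ with $C$ a large absolute constant.

Let $V=L\otimes\mathbb Q$. If $M(c)$ does not embed in $V$, both sides of the formula vanish. Otherwise, from now on let $M$ denote a copy of $M(c)$ in $V$. Then $L$ and $M$ are $N$-bounded, with $a_L=1$ and $a_M=c$. Put
$$\mathcal S=\{M'\in\operatorname{spn}^+M:M'\subset L\}.$$

**Lemma 11.** *If $\mathcal S$ is nonempty, then $|\mathcal S|\ge c^{n^2/100}N^{-2n^2}$.*

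*Proof.* Fix $M'\in\mathcal S$. It suffices to find, for each $p$, at least $c_p^{n^2/100}N_p^{-2n^2}$ lattices $gM_p'\subset L_p$ with $g\in G^+(\mathbb Q_p)$.

Write $c_p/N_p^2=p^t$. If $t\le0$, the lattice $M_p'$ alone suffices. Suppose $t\ge1$. Apply (F5) to the $N_p^2$-maximal lattice $\Lambda=N_p\hat L\subset L_p$ and to a hull $\Lambda'$ of $M'$, which is $c$-maximal.

The rotation $e_i\mapsto p^{a_i}e_i$, $f_i\mapsto p^{-a_i}f_i$ has spinor norm $p^{\sum a_i}$. So an element of $G^+(\mathbb Q_p)$ moves $\Lambda'$ to a lattice with $\alpha_1=\dots=\alpha_{k-1}=t$ and $\alpha_k\in\{t-1,t\}$. This lattice lies in $\Lambda$.

Next apply the maps $f_i\mapsto f_i+\sum_jb_{ij}e_j$ for $i,j<k$, with $(b_{ij})$ integral and alternating. They lie in $G^+(\mathbb Q_p)$ and preserve $\Lambda$. The resulting lattice determines $(b_{ij})$ modulo $p^t$. We thus get $p^{t(k-1)(k-2)/2}$ distinct lattices $g\Lambda'\subset L_p$.

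Each $g\Lambda'$ lies between $gM_p'$ and $N_p^{-1}gM_p'$. So a given lattice $gM'_p$ arises from at most $N_p^{n^2}$ of them. Finally, $(k-1)(k-2)/2\ge n^2/100$, because $k\ge3$ and $n\le2k+4$. The required bound follows. $\square$

Assume $\mathcal S\ne\emptyset$. Put $H=c^{n/1000}$ and $\mathcal S_0=\{M'\in\mathcal S:h(L,M')\le H\}$. For $M'\in\mathcal S_0$, some multiple $\lambda M'$ is an overlattice of index at most $H$ of a sublattice of $L$ of index at most $H$. This multiple determines $M'$, since the covolume of $M'$ is fixed. By (F1),
$$|\mathcal S_0|\le H^{2n+2}\le c^{n^2/400}.$$

Now consider a $K_L$-orbit of sublattices of $L$ in $\operatorname{gen}M$ with $h>H$. All primes dividing $h$ divide $cN$, so $P\le c$. We check the hypothesis of Theorem 5, for $C$ large in terms of $C_1$.

* If $n\ge2000C_1$, then $P^{C_1}\le H^{1/2}$ and $D^{C_1}\le H^{1/2}$.
* If $n<2000C_1$, then $D^{(n+1)C_1}\le H$.

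Let $\rho(M)=\#\{\gamma\in SO(V):\gamma M\subset L\}$, and sum Theorem 5 over these orbits. Each lattice in $\mathcal S_0$ contributes at most $|SO(M)|$ to $\rho(M)$. Moreover $\mathfrak m_0(M)|SO(M)|\le\|\delta_{M,M}\|^2\le D^{3n}$. Therefore
$$\big|\,\mathfrak m_0(M)\rho(M)-|\mathcal S|\,\big|\le H^{-1/200}|\mathcal S|+2D^{3n}|\mathcal S_0|.$$
By Lemma 11, the right side is at most
$$\big(c^{-n/200000}+2T^{29n^2}c^{-3n^2/400}\big)|\mathcal S|\le c^{-n/10^6}|\mathcal S|.$$
Thus $\rho(M)=(1+\varepsilon)|\mathcal S|/\mathfrak m_0(M)$ with $|\varepsilon|\le c^{-n/10^6}$. This also holds trivially when $\mathcal S=\emptyset$.

Finally, let $\bar M$ be the image of $M$ under a reflection of $V$. The number of sublattices of $L$ isometric to $M$ is $(\rho(M)+\rho(\bar M))/|O(M)|$, and $\operatorname{spn}M=\operatorname{spn}^+M\cup\operatorname{spn}^+\bar M$. If these two proper spinor genera coincide, then $\operatorname{mass}(\operatorname{spn}M)=\mathfrak m_0(M)/2$. If they differ, the mass is $\mathfrak m_0(M)$. In either case, adding the estimates for $M$ and $\bar M$ proves the theorem. $\square$

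## 8. Consequences and sharpness

**Proof of Corollary 2.** The norm condition is equivalent to $L(c)\otimes\mathbb Q\cong L\otimes\mathbb Q$ [CRS, proof of Theorem 1], so it is necessary. If it holds, then $L_p(c)$ embeds in an $(a/2)$-maximal lattice of $V_p$, which is isometric to $L_p$ by (F5). Also by (F5), each $L_p$ splits off three hyperbolic planes of the same scale, so $(*)$ holds. Thus $S(c)>0$ by (1), and Theorem 1 applies. $\square$

**Proof of Corollary 3.** Condition $(*)$ holds, so only local embeddings are needed. The unimodular lattices of rank $n$ and given parity form one genus, represented by $\mathbb Z^n$ or $E_8^{n/8}$. These two lattices have similar sublattices of every norm [CRS, Theorem 3]. This proves existence in (a), and proves (b) for odd $L$. For even $L$ and even $c$, use $\mathbb Z^n(c)\hookrightarrow\mathbb Z^n(2)\hookrightarrow E_8^{n/8}$.

Let $L$ be even and $c$ squarefree. The factor of (1) at $p\nmid c$ is 1. At $p\mid c$ it counts the maximal totally singular subspaces of the split quadratic space $L/pL$. There are $\prod_{i=0}^{n/2-1}(1+p^i)$ of these. $\square$

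For the bound on $\phi$, recall that an integral lattice of rank $d$ embeds in a unimodular lattice of rank $d+3$ [CS]. After adding copies of $\mathbb Z$, it embeds in an odd unimodular lattice $M$ of rank $n$, with $4\mid n$ and $12\le n\le d+11$. By Corollary 3(a), $M(c)$ embeds in $\mathbb Z^n$ for every $c\ge(d+11)^C$.

**Proof of Proposition 4.** By the Conway–Thompson theorem [MH, Ch. II, §9], for large $n$ there is an odd unimodular lattice $L_0$ of rank $n-1$ and minimum at least $n/20$. Put $L=\mathbb Z\perp L_0(N)$, which satisfies $(*)$. Choose $c=17j^2$ with $nN/80\le c<nN/20$.

Every vector of $L$ of norm less than $nN/20$ lies in the summand $\mathbb Z$. So $L$ has no vector of norm $c$, and hence no similar sublattice of norm $c$. On the other hand, $c$ is a square in $\mathbb Z_2$, and $L_p\cong\mathbb Z_p^n$ for odd $p$. So every $L_p$ has a similar sublattice of norm $c$. $\square$

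**Proof of Corollary 6.** Let $L,M\subset V$ be even unimodular, and take $N=2$. Choose a hyperbolic basis of $L_p$. Define $L^{(t)}$ by replacing $e_1,f_1$ with $p^te_1,p^{-t}f_1$, leaving the other completions unchanged. Then $L=L^{(0)},L^{(1)},\dots$ is a chain of $p$-neighbours, and $h(L,L^{(t)})=p^{2t}$. Every lattice in $K_LL^{(t)}$ is within $t$ steps of $L$.

The genus is a single proper spinor genus. By Theorem 5, this orbit contains a copy of $M$ once $p^{2t}\ge((2n)^{9n}p)^{C_1}$. This proves the upper bound.

For the lower bound, a ball of radius $t$ in the graph has at most $p^{nt}$ vertices. By the mass formula, the graph has at least $n^{n^2/4}e^{-O(n^2)}$ vertices, and it has at least two for $n\ge16$. $\square$

## References

[Ba] W. Banaszczyk, New bounds in some transference theorems in the geometry of numbers, *Math. Ann.* 296 (1993).

[BCIL] C. N. Beli, W. K. Chan, M. I. Icaza, J. Liu, On a Waring's problem for integral quadratic and hermitian forms, arXiv:1702.08854.

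[BHM] M. Baake, M. Heuer, R. V. Moody, Similar sublattices of the root lattice $A_4$, *J. Algebra* 320 (2008).

[BM] M. Baake, R. V. Moody, Similarity submodules and root systems in four dimensions, *Canad. J. Math.* 51 (1999).

[BSZ] M. Baake, R. Scharlau, P. Zeiner, Similar sublattices of planar lattices, *Canad. J. Math.* 63 (2011).

[BT] G. Bhowmik, M. Tsuzuki, Counting lattices with local Hecke series, arXiv:2512.24690.

[Ch] G. Chenevier, Statistics for Kneser $p$-neighbors, arXiv:2104.06846.

[COU] L. Clozel, H. Oh, E. Ullmo, Hecke operators and equidistribution of Hecke points, *Invent. Math.* 144 (2001).

[CRS] J. H. Conway, E. M. Rains, N. J. A. Sloane, On the existence of similar sublattices, *Canad. J. Math.* 51 (1999).

[CS] J. H. Conway, N. J. A. Sloane, Low-dimensional lattices V: Integral coordinates for integral lattices, *Proc. Roy. Soc. London A* 426 (1989).

[Ei] M. Eichler, *Quadratische Formen und orthogonale Gruppen*, Springer, 1952.

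[ELMW] M. Einsiedler, E. Lindenstrauss, A. Mohammadi, A. Wieser, Effective equidistribution of semisimple adelic periods and representations of quadratic forms, arXiv:2503.21068.

[EV] J. Ellenberg, A. Venkatesh, Local-global principles for representations of quadratic forms, *Invent. Math.* 171 (2008).

[GMO] A. Gorodnik, F. Maucourant, H. Oh, Manin's and Peyre's conjectures on rational points and adelic mixing, *Ann. Sci. Éc. Norm. Supér.* 41 (2008).

[HaM] M. Harada, T. Miezaki, On the existence of frames of some extremal odd unimodular lattices and self-dual $\mathbb Z_k$-codes, arXiv:1301.5172.

[HKK] J. S. Hsia, Y. Kitaoka, M. Kneser, Representations of positive definite quadratic forms, *J. Reine Angew. Math.* 301 (1978).

[Ho] R. Howe, On a notion of rank for unitary representations of the classical groups, in *Harmonic Analysis and Group Representations*, Liguori, 1982.

[HoM] R. Howe, C. C. Moore, Asymptotic properties of unitary representations, *J. Funct. Anal.* 32 (1979).

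[MH] J. Milnor, D. Husemoller, *Symmetric Bilinear Forms*, Springer, 1973.

[OM] O. T. O'Meara, *Introduction to Quadratic Forms*, Springer, 1973.

[PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[SX] P. Sarnak, X. Xue, Bounds for multiplicities of automorphic representations, *Duke Math. J.* 64 (1991).

[We] A. Weil, *Adeles and Algebraic Groups*, Birkhäuser, 1982.
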